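\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\Qab}{{\QQ^{\mathrm{ab}}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\cQ}{{\mathcal{Q}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\sgn}{{\operatorname{sgn}}}
\newcommand{\Irr}{{\operatorname{Irr}}}
\newcommand{\Lie}{{\operatorname{Lie}}}
\newcommand{\Spec}{{\operatorname{Spec}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\SU}{{\operatorname{SU}}}
\newcommand{\tw}[1]{{}^#1\!}
\let\eps=\epsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

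\title{Rigidity for exceptional groups in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every power $q$ of $2$ the simple groups $F_4(q)$, $E_6(q)$,
$\tw2E_6(q)$, $E_7(q)$ and $E_8(q)$ are Galois groups over the maximal abelian
extension of $\QQ$. With earlier work this accounts for all finite simple groups
other than the Suzuki and Ree groups in characteristic~$2$. The proof uses rigid
triples containing a long root element. Their structure constants are estimated
in large characteristic, and the outcome is carried to characteristic~$2$ by an
integrality theorem. Along the way we bound the values of irreducible characters
at long root elements by a power of the degree.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

A conjecture of Shafarevich implies that every finite group is a Galois group
over the maximal abelian extension $\Qab$ of $\QQ$. For simple groups the
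rigidity method has come close to proving this. Belyi \cite{Be} treated the
classical groups, and Malle \cite{Ma} the exceptional groups in good
characteristic. The monograph \cite[Chap.~II]{MM} covers the alternating,
sporadic and classical groups, the groups $G_2(q)$ and $\tw3D_4(q)$, and the
exceptional groups in odd characteristic. The gaps all lie among the exceptional
groups in characteristic~$2$. Here we close them for all groups which are not of
Suzuki or Ree type.

Our starting point is the method by which Guralnick and Malle \cite{GM14}
realized $E_8(p)$ over $\QQ$. They estimate a structure constant only as
$q\to\infty$. This shows that a variety of triples is irreducible. A generation
theorem then shows that it is one orbit, and the Lang--Steinberg theorem gives
rigidity over each finite field, however small. Their triple for $E_8$ is of no
use in characteristic~$2$, where two of its members become involutions. We
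therefore use other triples, and we let the characteristic vary as well as the
field.

Table~\ref{tab:triples} lists the classes. The class $C_2$ consists of long root
elements, while $C_1$ and $C_3$ are semisimple classes with the indicated
centralizers. In each column the three dimensions add up to $2\dim G$. For $E_8$
the class $C_1$ consists of elements of order~$5$, and $C_3$ is subregular.

\begin{table}[htbp]
\caption{The class triples} \label{tab:triples}
\[\begin{array}{|l|cccc|}
\hline
 G& F_4& E_6& E_7& E_8\\
\hline
 \text{centralizer for }C_1& A_2+\tilde A_1& A_2+2A_1& A_3+A_2+A_1& 2A_4\\
 \text{centralizer for }C_3& T_4& T_6& T_7& A_1T_7\\
 \dim C_1& 40& 62& 106& 200\\
 \dim C_2& 16& 22& 34& 58\\
 \dim C_3& 48& 72& 126& 238\\
\hline
\end{array}\]
\end{table}

We first prove rigidity in characteristic~$0$.

\begin{thm} \label{thm:char0}
 Let $G$ be a simply connected complex group of type $F_4$, $E_6$, $E_7$ or
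 $E_8$. For a general choice of classes as in Table~\ref{tab:triples}, the
 triples in $C_1\times C_2\times C_3$ with product~$1$ form a single $G$-orbit.
 The invariants of this orbit are Laurent polynomials, with integer coefficients,
 in the parameters of $C_1$ and $C_3$.
\end{thm}

The second assertion allows us to specialize to any parameter in
characteristic~$2$. This leads to the main result.

\begin{thm} \label{thm:main}
 Let $q=2^n$ with $n\ge1$. Each of the simple groups
 $$F_4(q),\quad E_6(q),\quad \tw2E_6(q),\quad E_7(q),\quad E_8(q)$$
 is the Galois group of a regular extension of $\Qab(t)$, and hence of infinitely
 many extensions of $\Qab$.
\end{thm}

Together with the results quoted from \cite[Chap.~II]{MM} this gives:

\begin{cor}
 Every finite simple group which is not of type $\tw2B_2$ or $\tw2F_4$ is a
 Galois group over $\Qab$.
\end{cor}

\begin{rems}
(a) We know of no earlier realization of the series $E_6(2^n)$, $\tw2E_6(2^n)$
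and $E_8(2^n)$. The types $F_4$ and $E_7$ are included because the same proof
applies. We make no claim of priority where they overlap with
\cite[Sect.~II.5]{MM}.\par
(b) The realizations of exceptional groups over $\QQ$ itself in
\cite{Yu,GM14,GLY} concern prime fields of odd order. The Suzuki and Ree groups
are not treated here; see the last section.\par
(c) Triples with a root element go back to Belyi, and the use of large cyclic
tori to force generation to \cite{Ma}. The numerical data in the columns $E_6$
and $E_7$ also occur in physics, among the free-field fixtures of
\cite{CDT,CDTZ}. Our use of unipotent supports to bound character values follows
\cite{BLST}. The cancellation for general eigenvalues is familiar from
\cite{HLV} in type~$A$.
\end{rems}

The character estimates are in Section~\ref{sec:struct}. They use no machine
computation beyond published tables. Proposition~\ref{prop:root} may be useful
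elsewhere. For instance, in $E_8$ and large characteristic it bounds a character
at a long root element by a constant times $\chi(1)^{23/29}$; compare \cite{LT},
where the ratio to $\chi(1)$ is bounded by a fixed power of~$q$.
Theorem~\ref{thm:char0} is proved in Section~\ref{sec:zero}, generation in
Section~\ref{sec:gen}, and Theorem~\ref{thm:main} in Section~\ref{sec:rigid}.

\subsection*{Notation}
Let $G$ be the simply connected Chevalley group, with split maximal torus $T$ and
Weyl group $W$. Simple roots are numbered as in Bourbaki.

For $G=F_4,E_6,E_7$ let $L$ be the standard Levi subgroup with simple roots
$\{\alpha_1,\alpha_2,\alpha_4\}$, $\{\alpha_1,\alpha_2,\alpha_4,\alpha_6\}$ and
$\{\alpha_i\mid i\ne4\}$ respectively. Put $Z=Z(L)^\circ$ and $Y=T$. For $E_6$
the centre of $L$ is connected, and $L$ is stable under the graph automorphism.

For $G=E_8$ we exclude characteristic~$5$. There is a unique class of elements of
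order~$5$ whose centralizer $L$ has type $2A_4$. Let $z_0\in T$ belong to it, and
put $Z=\{z_0\}$. Let $Y=\ker\alpha$ for a fixed simple root $\alpha$. This is a
maximal torus of the subgroup $E_7$ which centralizes the root subgroups
$U_{\pm\alpha}$.

We regard $\cT=Z\times Y$ as a split torus over $\ZZ$; for $E_8$ it is just $Y$.
Let $t=(z,y)\in\cT$. We write $C_1(z)$ for the union of the conjugates of $zU$,
where $U$ is the unipotent radical of the standard parabolic subgroup with Levi
factor $L$. For $E_8$ we let $C_1(z_0)$ be the class of $z_0$. Define $C_3(y)$ in
the same way from the Levi subgroup $C_G(Y)$. If $C_G(z)=L$ then $C_1(z)$ is the
class of $z$, and similarly for $y$. Set
$$X(t)=\{(x_1,x_2,x_3)\in C_1(z)\times C_2\times C_3(y)\mid x_1x_2x_3=1\}.$$
We call $t$ \emph{general} if the following hold for its image in the adjoint
group.
\begin{enumerate}[\rm(i)]
 \item The centralizers of $z$ and $y$ are the images of $L$ and $C_G(Y)$.
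 \item Suppose that $M\ge T$ is a proper Levi subgroup and $z'y'\in[M,M]$, where
  $z',y'$ are $W$-conjugates of $z,y$. Then $G=E_8$, $M$ has type $E_7$, and
  $z',y'\in[M,M]$.
 \item If $G=E_8$, then $\gamma(y)^5\ne1$ for all roots $\gamma\ne\pm\alpha$.
\end{enumerate}
The general points contain a dense open subset of $\cT$. For (ii), note that a
non-trivial character of $M$ is non-constant on a $W$-conjugate of $Y$, unless
$G=E_8$ and it is a multiple of the corresponding conjugate of~$\alpha$.

\section{Structure Constants} \label{sec:struct}

In this section $p$ is a fixed, sufficiently large prime and $q$ is a large power
of~$p$. The letter $G$ denotes the \emph{adjoint} group over $\overline\FF_p$,
with its split Frobenius map $F$ over $\FF_q$. Bounds and implied constants are
independent of~$q$.

Let $M$ be a connected reductive group over $\FF_q$, with $N_M$ positive roots.
For unipotent $v\in M$ put $a_M(v)=\frac12\dim v^M$. For $\psi\in\Irr(M^F)$ let
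$A(\psi)$ be the degree of its degree polynomial, so that
$\psi(1)\asymp q^{A(\psi)}$.

Let $E$ be an $F$-stable irreducible character of the Weyl group of $M$. We write
$R_E$ for the restriction of the corresponding almost character to the unipotent
elements. Let $\cO_E$ be the class attached to $E$ by the Springer
correspondence, normalized so that the trivial character gives the regular class.
We use the following facts from \cite[\S24]{Lu86} and \cite{Sp}.
\begin{itemize}
 \item $R_E$ vanishes outside the closure of $\cO_E$, and
  $|R_E(v)|\ll q^{N_M-a_M(v)}$.
 \item The $R_E$ with $\cO_E=\cO$ are linearly independent on $\cO^F$.
 \item The fake degree $R_{E\otimes\sgn}(1)$ has degree at most $a_M(\cO_E)$.
 \item Orthogonal projection onto the span of the $R_E$ preserves the space of
  functions supported on $\cO^F$, for each unipotent class $\cO$.
\end{itemize}

\begin{lem} \label{lem:support}
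 Assume that $M$ has connected centre. Let $\psi\in\Irr(M^F)$, and let $g\in M^F$
 be semisimple with connected centralizer $C$. Then the projection of the
 function $v\mapsto\psi(gv)$ onto the span of the Green functions of $C$ has the
 form $\sum_E m_ER_{E\otimes\sgn}$, where the $m_E$ are bounded and $m_E=0$ unless
 $a_M(\cO_E)\le A(\psi)$. In particular
 $$|\psi(g)|\ll q^{a_C(v)}\quad\text{for some unipotent $v\in C$ with }
   a_M(v)\le A(\psi).$$
\end{lem}

\begin{proof}
The uniform projection of $\psi$ is a combination of boundedly many
Deligne--Lusztig characters with bounded coefficients. The character formula
\cite[Thm.~7.2.8]{Ca} gives an expression of the stated form with bounded $m_E$.
Let $\psi^*$ be the irreducible character which is Alvis--Curtis dual to $\psi$.
Duality multiplies each Deligne--Lusztig character by the sign attached to its
torus. So the corresponding projection for $\psi^*$ is $\pm\sum_Em_ER_E$, for
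suitable normalizations of the $R_E$.

The degree polynomial of $\psi^*$ vanishes at $0$ to the order $N_M-A(\psi)$.
Hence the unipotent support of $\psi^*$ has dimension $2A(\psi)$. By Lusztig's
theorem \cite[Thm.~11.2]{Lu92}, $\psi^*$ vanishes on every element whose
unipotent part lies in a class of larger dimension. Therefore $\sum_Em_ER_E$
vanishes on all classes $\cO$ of $C$ with $a_M(\cO)>A(\psi)$. Apply this to the
maximal classes among the $\cO_E$ with $m_E\ne0$ to obtain the first claim. The
characteristic function of the identity lies in the span of the Green functions,
so we may evaluate at $v=1$. This gives the second claim.
\end{proof}

Let $P$ be the stabilizer of the highest root space, and $M_0$ a Levi factor of
$P$. Let $\kappa$ be the maximum of $a_{M_0}(v)/a_G(v)$ over the non-trivial
unipotent $v\in M_0$, and put $\beta=(1-\kappa)/2$. The values of $\kappa$ are
given in \cite[Thm.~1.7]{BLST}:
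\[\begin{array}{|c|cccc|}
\hline
 G& F_4& E_6& E_7& E_8\\
 M_0& C_3& A_5& D_6& E_7\\
\hline
 \kappa& 7/15& 1/2& 5/9& 17/29\\
 \beta& 4/15& 1/4& 2/9& 6/29\\
\hline
\end{array}\]

\begin{prop} \label{prop:root}
 Let $u\in G^F$ be a long root element. Then
 $|\chi(u)|/\chi(1)\ll q^{-\beta A(\chi)}$ for all $\chi\in\Irr(G^F)$.
\end{prop}

\begin{proof}
The long root elements form a single class of $G^F$, whose characteristic
function lies in the span of the Green functions. By Lemma~\ref{lem:support} with
$g=1$, it suffices to show that
\begin{equation} \label{eq:green}
 |R_{E\otimes\sgn}(u)|\ll q^{(1-\beta)a_G(\cO_E)}.
\end{equation}
Identify unipotent elements with nilpotent elements of $\fg=\Lie(G)$. Let
$\langle\ ,\ \rangle$ be the Killing form and $\vartheta$ a non-trivial additive
character of $\FF_q$. The Fourier transform commutes with Deligne--Lusztig
induction from tori up to sign (see \cite{Sp,Le}). Hence, for nilpotent $\eta$,
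\begin{equation} \label{eq:fourier}
 R_{E\otimes\sgn}(\eta)=q^{-N_G}\sum_{\xi\text{ nilpotent}}
   R_E(\xi)\,\vartheta(\langle\xi,\eta\rangle).
\end{equation}

Let $\omega(\xi)$ be the average of $\vartheta(\langle\xi,\eta\rangle)$ over the
long root vectors $\eta\in\fg^F$. These form the punctured cone over the smooth
projective variety $V=G/P$, of dimension $m$ say. Let $\xi\ne0$, and let $V_\xi$
be the hyperplane section of $V$ defined by $\xi$. The sum over the cone equals
$q|V_\xi^F|-|V^F|$. This is $O(q^{(m+\delta+2)/2})$, where $\delta$ is the
dimension of the singular locus of $V_\xi$ (see \cite{Sk}). Thus
$|\omega(\xi)|\ll q^{-(m-\delta)/2}$.

The tangent space to the cone at $\eta$ is $[\fg,\eta]$. So the singular points
are given by the $\eta$ with $[\xi,\eta]=0$, and for these $\xi$ lies in the
corresponding conjugate of $\Lie(P)$. Consider the conjugates of $\Lie(P)$ which
contain $\xi$ and for which the image of $\xi$ in the Levi quotient lies in a
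given class $\cO'$ of $M_0$. By \cite[Prop.~1.2]{Lu84} they form a variety of
dimension at most $m-a_G(\xi)+a_{M_0}(\cO')$. If there are any, then $\cO'$ lies
in the closure of the $G$-class of $\xi$, so $a_{M_0}(\cO')\le\kappa a_G(\xi)$.
Therefore $m-\delta\ge(1-\kappa)a_G(\xi)$, that is,
$$|\omega(\xi)|\ll q^{-\beta a_G(\xi)}.$$
This also holds for $\xi=0$.

Now average \eqref{eq:fourier} over the long root vectors. A class of dimension
$2a$ contributes $O(q^{-N_G}q^{2a}q^{N_G-a}q^{-\beta a})=O(q^{(1-\beta)a})$. Only
classes in the closure of $\cO_E$ occur, and \eqref{eq:green} follows.
\end{proof}

We next compare class dimensions in $L$ and in $G$. All simple factors of $L$
have type~$A$, so its unipotent classes are given by partitions. Each is regular
in a subsystem subgroup, whose type is the Bala--Carter label of the class in
$G$. The one exception is $2A_4$, which gives $E_8(a_7)$. The dimensions are in
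\cite[\S13.1]{Ca}. For each non-trivial class $v$ of the subgroup in
Table~\ref{tab:dims}, the table contains a pair $(d,A)$ such that $v$ has
dimension at most $2d$ in the subgroup and at least $2A$ in the overgroup.

\begin{table}[htbp]
\caption{Half dimensions $(d,A)$ of unipotent classes} \label{tab:dims}
\[\begin{array}{|l|l|}
\hline
 A_2+\tilde A_1<F_4& A_1\,(2,8),\ A_1{+}\tilde A_1\,(3,14),\
   A_2{+}\tilde A_1\,(4,17)\\
\hline
 A_2+2A_1<E_6& A_1\,(2,11),\ 2A_1\,(3,16),\ 3A_1\,(4,20),\ A_2{+}2A_1\,(5,25)\\
\hline
 A_3+A_2+A_1<E_7& A_1\,(3,17),\ 2A_1\,(5,26),\ (3A_1)'\,(6,32),\ 4A_1\,(7,35),\\
  & A_2{+}2A_1\,(8,41),\ 2A_2{+}A_1\,(9,45),\ A_3{+}A_2{+}A_1\,(10,50)\\
\hline
 2A_4<E_8& A_1\,(4,29),\ 2A_1\,(8,46),\ 3A_1\,(10,56),\ 4A_1\,(12,64),\\
  & A_2{+}2A_1\,(13,73),\ A_2{+}3A_1\,(14,77),\ 2A_2{+}A_1\,(15,81),\\
  & 2A_2{+}2A_1\,(16,84),\ A_3{+}A_2{+}A_1\,(17,91),\ 2A_3\,(18,94),\\
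  & A_4{+}A_3\,(19,100),\ E_8(a_7)\,(20,104)\\
\hline
 A_4+A_2<E_7& A_1\,(4,17),\ 2A_1\,(6,26),\ (3A_1)'\,(8,32),\
   A_2{+}A_1\,(9,38),\\
  & A_2{+}2A_1\,(10,41),\ 2A_2{+}A_1\,(11,45),\ A_3{+}A_2\,(12,49),\\
  & A_4{+}A_2\,(13,53)\\
\hline
\end{array}\]
\end{table}

Put $e=1$ if $G=E_8$, and $e=0$ otherwise. Inspection of the table gives:

\begin{lem} \label{lem:dims}
 \begin{enumerate}[\rm(a)]
  \item If $v\in L$ is unipotent and $A\ge a_G(v)$, where $2A$ is the dimension
   of a non-trivial unipotent class of $G$, then $a_L(v)+e<\beta A$.
  \item If $v$ is unipotent in the Levi subgroup $C$ of type $A_4+A_2$ of $E_7$,
   then $a_C(v)\le\min\{13,\frac14a_{E_7}(v)\}$.
 \end{enumerate}
\end{lem}

\begin{thm} \label{thm:count}
 Let $t=(z,y)\in\cT(\overline\FF_p)$ be general. Let $X_\ad(t)$ be the variety of
 triples with product~$1$ in the images of the three classes in the adjoint
 group, and let $f$ be the order of the centre of the simply connected group.
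 Then
 $$|X_\ad(t)(\FF_q)|=(f+o(1))\,q^{\dim G}$$
 as $q\to\infty$, where $q\equiv1\pmod6$ and $t\in\cT(\FF_q)$.
\end{thm}

\begin{proof}
The rational points of each of the three classes form one class of $G^F$. So the
number in question is
$$(1+o(1))\,q^{\dim G}\sum_{\chi\in\Irr(G^F)}
   \frac{\chi(z)\chi(u)\chi(y)}{\chi(1)},$$
with $u$ a long root element. Each of the $f$ linear characters contributes~$1$.
We show that the other characters contribute $o(1)$ altogether.

\medskip\noindent{\bf Step 1.} Grouping the characters.

Let $\chi$ lie in the Lusztig series of $s_0\in G^{*F}$. Let $M^*$ be the
smallest Levi subgroup containing $C_{G^*}(s_0)$, and $M\le G$ its dual. Then
$\chi=\pm R_M^G(\psi)$, with $\psi$ in the series of $s_0$ in $M^F$
\cite[Thm.~13.25]{DM}. The character $\chi$ arises in this way from exactly
$|N_G(M)^F/M^F|$ characters of $M^F$. Each $s\in Z(M^*)^{\circ F}$ defines a
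linear character $\hat s$ of $M^F$ \cite[Prop.~13.30]{DM}. As $s_0$ is isolated
in $M^*$, the relevant pairs $(M,\psi)$ fall into boundedly many orbits under
conjugation and multiplication by the $\hat s$.

It therefore suffices to fix $(M,\psi)$ and to sum over the characters
$\chi_s=\pm R_M^G(\hat s\psi)$, where $s$ runs through the set $S$ of those
$s\in Z(M^*)^{\circ F}$ with $C_{G^*}(ss_0)\le M^*$. The values $\chi_s(1)$ and
$\chi_s(u)$ do not depend on $s$. Put $A=A(\chi_s)=A(\psi)+N_G-N_M$; we may
assume that $A>0$.

\medskip\noindent{\bf Step 2.} The individual terms.

By the character formula \cite[Prop.~12.2]{DM},
$$\chi_s(z)=\sum_{z'}c(z')\,\hat s(z'),\qquad
  c(z')=\pm|C_G(z')^F:C_M(z')^F|_{p'}\,\psi(z'),$$
where $z'$ runs over the boundedly many classes of $M^F$ in the class of $z$. The
same holds for $y$, and there $|c(y')|\ll q^e$ by Lemma~\ref{lem:support}.

Put $C=C_G(z')$, a conjugate of $L$. By Lemma~\ref{lem:support},
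$|\psi(z')|\ll q^{a_{C\cap M}(v)}$ for some unipotent $v\in C\cap M$ with
$a_M(v)\le A(\psi)$. Let $Q$ be a parabolic subgroup of $G$ with Levi factor $M$.
The class of $C$ induced from that of $v$ contains an element $v_1\in vR_u(Q)$.
We have
$$a_C(v_1)=a_{C\cap M}(v)+N_C-N_{C\cap M},\qquad
  a_G(v_1)\le a_M(v)+N_G-N_M\le A.$$
Hence $|c(z')|\ll q^{a_C(v_1)}$. Proposition~\ref{prop:root} and
Lemma~\ref{lem:dims}(a) now give
\begin{equation} \label{eq:term}
 |c(z')c(y')\chi_s(u)|/\chi_s(1)=o(1).
\end{equation}

\medskip\noindent{\bf Step 3.} Summation over $s$.

We must multiply \eqref{eq:term} by $\sigma=\sum_{s\in S}\hat s(z'y')$. The
complement of $S$ is defined by the vanishing of roots outside $M^*$. By
inclusion and exclusion, $\sigma$ is thus a bounded combination of sums over
cosets of the groups $Z(M'^*)^{\circ F}$, for $F$-stable Levi subgroups
$M'\ge M$. Such a sum vanishes unless $z'y'\in[M',M']$. Since $t$ is general,
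there are two possibilities.

If only $M'=G$ contributes, then $\sigma=O(1)$ and we are done by
\eqref{eq:term}.

Otherwise $G=E_8$, $\sigma=O(q)$, and $z',y'\in[M',M']$ for some $M'\ge M$ of
type $E_7$. Then $C\cap M'$ is the centralizer of a root subgroup $\SL_2$ in
$C$, so it has type $A_4+A_2$. In particular $N_C-N_{C\cap M'}=7$ and
$N_G-N_{M'}=57$. Repeat Step~2 with $M'$ in place of $G$. By
Lemma~\ref{lem:dims}(b) we get $|c(z')|\ll q^{7+d}$ for some $d$ with $d\le13$
and $4d\le A-57$. So the contribution is $O(q^\lambda)$ with
$$\lambda=1+1+7+d-\frac{6A}{29}\le 9-\frac{342}{29}+\frac{5d}{29}
  \le-\frac{16}{29}.\qedhere$$
\end{proof}

\section{Common Eigenvectors} \label{sec:eigen}

From now on $G$ is again simply connected.

\begin{lem} \label{lem:eigen}
 Let $x_1,x_2,x_3\in\GL(V)$ have product~$1$, and let $x_2-1$ have rank $m$. Then
 $\dim\ker(x_3-c^{-1})\ge\dim\ker(x_1-c)-m$ for every scalar $c\ne0$.
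\end{lem}

\begin{proof}
The element $x_3$ acts as $c^{-1}$ on $\ker(x_1-c)\cap\ker(x_2-1)$.
\end{proof}

\begin{lem} \label{lem:e7}
 Let $G=E_8$, and let $x_1,x_2,x_3$ be elements with product~$1$ in the subgroup
 $E_7$ centralizing $U_{\pm\alpha}$. Suppose that $x_1$ is $G$-conjugate to
 $z_0$, that $x_2$ is a long root element or trivial, and that $x_3\in Y$. Then
 $\gamma(x_3)^5=1$ for some root $\gamma\ne\pm\alpha$.
\end{lem}

\begin{proof}
The roots $\gamma$ with $\langle\gamma,\alpha^\vee\rangle=1$ afford the
$56$-dimensional module $V$ of $E_7$. On $V$ the rank of $x_2-1$ is at most $12$.
The group $\langle U_{\pm\alpha}\rangle$ lies in one of the two factors of
$C_G(x_1)$. One eigenspace of $x_1$ on $\Lie(G)$ is the tensor product of the
exterior square of a $5$-dimensional module for that factor with a
$5$-dimensional module for the other. On this eigenspace $\alpha^\vee$ has the
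weight~$1$ with multiplicity $3\cdot5$. So $x_1$ has an eigenspace of dimension
at least $15$ on $V$, and Lemma~\ref{lem:eigen} applies.
\end{proof}

\section{Characteristic Zero} \label{sec:zero}

\subsection{Uniqueness}

\begin{prop} \label{prop:orbit}
 There is a dense open subset $\cT^\circ$ of $\cT_\QQ$ such that for
 $t\in\cT^\circ(\CC)$ the variety $X(t)$ is a single $G(\CC)$-orbit, and no triple
 in it lies in a proper parabolic subgroup.
\end{prop}

\begin{proof}
First work over $\overline\FF_p$ for large $p$, with $t$ general. Every component
of $X(t)$ has dimension at least $\sum\dim C_i-\dim G=\dim G$. The variety
$X_\ad(t)$ is the disjoint union of the images of the $X(z,\zeta y)$ for
$\zeta\in Z(G)$. For $t$ in a dense open set these $f$ varieties have the same
dimension and the same number of components. By Theorem~\ref{thm:count} and the
Lang--Weil estimate, each is irreducible of dimension $\dim G$. This property is
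constructible in $\cT$ and holds for all large $p$. So it holds on a dense open
subset $\cT^\circ$ of $\cT_\QQ$, which we may take to consist of general points.

Suppose that a triple in $X(t)$ lies in a proper parabolic subgroup. Its
projection to a Levi factor $M$ is a triple with product~$1$ in
$C_1(z)\times(C_2\cup\{1\})\times C_3(y)$. Its middle entry lies in $[M,M]$. By
condition (ii), $G=E_8$ and the projection lies in a subgroup $E_7$. Now
Lemma~\ref{lem:e7} contradicts condition (iii).

Hence every triple in $X(t)$ has a finite centralizer, and all orbits have
dimension $\dim G$. As $X(t)$ is irreducible of that dimension, it is one orbit.
\end{proof}

\subsection{Integrality}

Let $\cQ=\Spec\,\ZZ[G\times G]^G$, where $G$ acts by simultaneous conjugation. We
identify a triple with product~$1$ with the pair of its first two entries. By
Seshadri's theorem \cite{Se}, $\cQ$ is of finite type over $\ZZ$. Moreover, for an
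algebraically closed field $k$, each fibre of $G(k)^2\to\cQ(k)$ contains exactly
one closed orbit. By Proposition~\ref{prop:orbit}, the orbit $X(t)$ defines a
rational map $\Psi$ from $\cT$ to $\cQ$. It commutes with field automorphisms, so
it is defined over $\QQ$. After shrinking $\cT^\circ$ we may assume that $\Psi$
is regular there.

We use the following theorem of Klevdal and Patrikis \cite[Thm.~1.2]{KP}, in the
case of the thrice punctured sphere. Suppose that a representation of the
fundamental group into the semisimple group $G(\CC)$ lies in no proper parabolic
subgroup, is cohomologically rigid, and has quasi-unipotent local monodromies.
Then it is conjugate to a representation into $G(R)$, where $R$ is the ring of
integers of a number field.

In our situation cohomological rigidity amounts to the equality
$\sum\dim C_i=2\dim G$. So the theorem applies to $X(t)$ for every torsion point
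$t\in\cT^\circ$.

\begin{lem} \label{lem:laurent}
 A rational function $\phi\in\QQ(\cT)$ which takes algebraic integer values at
 all torsion points of a dense open subset lies in $\ZZ[\cT]$.
\end{lem}

\begin{proof}
Write $\phi=a/b$ with $a,b$ coprime in the factorial ring $\ZZ[\cT]$. Suppose
that $b$ is not a unit. Then some maximal ideal contains $b$ but not $a$. It
gives a point $\bar t\in\cT(\overline\FF_\ell)$ for some prime $\ell$. Fix a
prime of $\overline\QQ$ above $\ell$. The torsion points reducing to $\bar t$
form a coset of the group of points of $\ell$-power order, so they are Zariski
dense. At any of them where $\phi$ is defined, its value is not integral. This is
a contradiction.
\end{proof}

Apply Lemma~\ref{lem:laurent} to generators of $\ZZ[G\times G]^G$. It shows that
$\Psi$ extends to a morphism $\cT\to\cQ$ over $\ZZ$. This completes the proof of
Theorem~\ref{thm:char0}.

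The morphism $\Psi$ has the following symmetries. They hold on a dense subset of
$\cT(\CC)$ by uniqueness, and hence everywhere.
\begin{itemize}
 \item $\Psi(w_1z,w_2y)=\Psi(z,y)$ if $w_1\in W$ normalizes $Z$ and $w_2\in W$
  normalizes $Y$.
 \item For $E_6$, $\Psi$ commutes with the graph automorphism.
 \item For $E_6$ and $\zeta\in Z(G)$, the point $\Psi(\zeta z,\zeta^{-1}y)$
  arises from $\Psi(z,y)$ by the map
  $(x_1,x_2,x_3)\mapsto(\zeta x_1,x_2,\zeta^{-1}x_3)$.
\end{itemize}

\subsection{Reduction modulo $2$}

From now on $k=\overline\FF_2$. For $t\in\cT(k)$ let $\Omega(t)$ be the closed
orbit of triples over $k$ which lies above $\Psi(t)$.

\begin{prop} \label{prop:reduce}
 Let $t=(z,y)\in\cT(k)$ be arbitrary.
 \begin{enumerate}[\rm(a)]
  \item $\Omega(t)\subseteq C_1(z)\times(C_2\cup\{1\})\times C_3(y)$.
  \item Suppose that a triple in $X(t)$ generates a group which lies in no proper
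   parabolic subgroup and has no non-zero coinvariants on $\Lie(G)$. Then this
   triple lies in $\Omega(t)$.
 \end{enumerate}
\end{prop}

\begin{proof}
Let $R$ be the strict henselization of $\ZZ$ at $2$. As $z$ varies, the set
$C_1(z)$ is the image of the bundle with fibre $zU$ over a flag variety. This
bundle is smooth over $Z_R$ and proper over $G\times Z_R$. The same applies to
$C_3(y)$, and to $C_2\cup\{1\}$, using the highest root subgroup. For $E_8$ the
class of $z_0$ is itself smooth over $R$ and closed in $G$, as $5$ is invertible.
Let $\mathcal C$ be the product of these three schemes. It is smooth over
$\cT_R$, and multiplication gives a morphism $\mu:\mathcal C\to G\times\cT_R$.

(a) Choose a torsion point $t'\in\cT^\circ$ which reduces to $t$. By \cite{KP},
$X(t')$ contains an integral triple. Its reduction maps to $\Psi(t)$, and by
properness it lies in $C_1(z)\times(C_2\cup\{1\})\times C_3(y)$. This set is
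closed and stable under conjugation, so it contains $\Omega(t)$.

(b) Lift the triple $(x_1,x_2,x_3)$ to a point of $\mathcal C(k)$, and put
$\fg=\Lie(G)$. By conjugating the three entries separately, we see that the image
of the differential of $\mu$ along the fibre contains
$(1-x_1)\fg+x_1(1-x_2)\fg$. This subspace equals $(1-x_1)\fg+(1-x_2)\fg$, which
is $\fg$ by assumption. So $\mu$ is smooth at our point, and
$\mu^{-1}(1\times\cT_R)$ is smooth over $\cT_R$ there.

On this smooth locus the points of characteristic~$0$ over $\cT^\circ$ are dense.
At those points the natural map to $\cQ$ agrees with $\Psi$. Hence our triple
maps to $\Psi(t)$. Its orbit is closed, since it lies in no proper parabolic
subgroup \cite{BMR}. So the orbit is $\Omega(t)$.
\end{proof}

\section{Generation in Characteristic Two} \label{sec:gen}

Let $q=2^n$, let $S$ be one of the groups in Theorem~\ref{thm:main}, and let $F$
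be the corresponding Frobenius map of $G$ over $k$. For types $F_4$, $E_7$ and
$E_8$ put $\hat G=G$, so that $S=\hat G^F$. For $S=E_6^\eps(q)$ let $\hat G$ be
the central product of $G$ with a one-dimensional torus $Z(\hat G)$, on which $F$
acts as the $\eps q$-th power. Then $\hat G^F/Z(\hat G)^F=G_\ad^F$, and $S$ has
index $\gcd(3,q-\eps)$ in this group.

\subsection{The choice of parameters}

We choose $\hat y\in\hat G^F$ whose image in $G_\ad^F$ generates a cyclic torus of
the order given in Table~\ref{tab:tori}.

\begin{table}[htbp]
\caption{Tori and their maximal overgroups in $S$} \label{tab:tori}
\[\begin{array}{|l|l|l|}
\hline
 S& \text{order of the torus}& \text{maximal overgroups}\\
\hline
 F_4(q),\ q\ge4& q^4-q^2+1& \tw3D_4(q).3\ \text{(long or short roots)}\\
 F_4(2)& 17& B_4(2),\ C_4(2)\\
 E_6^\eps(q)& q^6+\eps q^3+1& A_2^\eps(q^3).3\\
 E_7(q)& (q+1)(q^6-q^3+1)& N_G(E_6T_1)^F\\
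 E_8(q)& q^7+1& \text{see Lemma~\ref{lem:e8over}}\\
\hline
\end{array}\]
\end{table}

The last column lists the maximal subgroups of $S$ which contain the intersection
of the torus with $S$. For $q\ge4$ it is due to Weigel \cite{We}; see also
\cite[\S2]{GM12}. For $q=2$ it follows from \cite{NW,KW,Wi,BBR}. In the first
four rows $\hat y$ is regular, and so is its $r$-part for a suitable primitive
prime divisor $r$ of the order of the torus.

For $E_8$ the torus is taken in $\SU_8(q)<E_7(q)$. Let $r$ be a primitive prime
divisor of $2^{14n}-1$, where we take $r=113$ if $n=2$. Then $r$ divides $q^7+1$,
and $r\equiv1\pmod{14n}$. It follows that $r=43$ or $r>61$.

The $r$-part of $\hat y$ lies in a subgroup of type $A_6$. Its eigenvalues on the
natural module have the form $\lambda^{b^i}$, where $b$ has order $7$ modulo $r$.
Each root other than $\pm\alpha$ restricts to this $A_6$ as a difference of two
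weights of the natural module, or as plus or minus a sum of at most three
distinct ones. The corresponding sums of seventh roots of unity have norm $1$,
$7$ or $8$. Hence
\begin{equation} \label{eq:roots}
 \text{every root other than $\pm\alpha$ has a value on $\hat y$ of order
 divisible by $r$.}
\end{equation}
In particular $\hat y$ and its $r$-part have the same centralizer $A_1T_7$.

Next we choose $t=(z,y)\in\cT(k)$ and $a\in Z(\hat G)$. For $F_4$, $E_7$ and
$E_8$ let $a=1$, and let $y\in Y$ be conjugate to $\hat y$. Let $z\in Z$ have
order $q+1$ for $F_4$, let $z=1$ for $E_7$, and let $z=z_0$ for $E_8$. For $F_4$
we have $F(z)=z^{-1}$, which is conjugate to $z$ under $-1\in W$.

For $E_6$, since $Z$ is connected, Lang's theorem gives an $F$-fixed element
$\hat z\in Z\cdot Z(\hat G)$ with $\hat z\hat y\in G$. Write $\hat z=az$ with
$a\in Z(\hat G)$ and $z\in Z$, and let $y\in T$ be conjugate to $a\hat y$. With
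$\zeta=aF(a)^{-1}\in Z(G)$ we have $F(z)=\zeta z$, and $F(y)$ is conjugate to
$\zeta^{-1}y$.

By the symmetries of $\Psi$, in all cases the orbit
$$\hat\Omega=\{(ax_1,x_2,a^{-1}x_3)\mid(x_1,x_2,x_3)\in\Omega(t)\}$$
is $F$-stable. By the Lang--Steinberg theorem it contains a triple
$(g_1,g_2,g_3)$ of elements of $\hat G^F$. Put $\Gamma=\langle g_1,g_2\rangle$.

By Proposition~\ref{prop:reduce}(a), $g_3$ is conjugate to $\hat y$. The
semisimple part of $g_1$ is conjugate to $az$, so it is not conjugate to
$\hat y^{-1}$. Hence $g_2\ne1$, and $g_2$ is a long root element.

\subsection{Overgroups}

We use the following fact \cite[Prop.~1.13]{LLS}. A long root element of $G$
which lies in a connected reductive subgroup lies in one of its simple factors,
and is a root element of that factor.

\begin{lem} \label{lem:e8over}
 A maximal subgroup of $E_8(q)$ which contains $\hat y$ and a long root element
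 is a parabolic subgroup of type $E_7$, or the normalizer of a subgroup of type
 $A_1(q)E_7(q)$, $D_8(q)$ or $\tw2A_8(q)$.
\end{lem}

\begin{proof}
We go through the list of maximal subgroups in \cite[Thm.~8]{LS03}. The order of
the subgroup is divisible by $r$, and $q$ has order $14$ modulo $r$. Among the
parabolic subgroups, the subgroups of maximal rank \cite{LSS} and
$G_2(q)\times F_4(q)$, this leaves only those in the statement. Subfield
subgroups have order prime to $r$, by the choice of $r$.

The exotic local subgroups, and the almost simple subgroups whose socle is not of
Lie type in characteristic~$2$ (listed in \cite{LS99}), have orders divisible
neither by $43$ nor by a prime greater than $61$.

It remains to consider a socle of Lie type over a field of order $2^m$. Its
untwisted rank is at most $4$. Moreover, either $m\le4$, or the socle has type
$A_1$ or $\tw2B_2$ and $2^m\le1312$. Since $7$ divides the order of $2$ modulo
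$r$, only $A_1(2^7)$ and $\tw2B_2(2^7)$ are possible. An element of order $q^7+1$
then forces $q=2$ and the socle $A_1(2^7)$. In that case all involutions of the
subgroup are long root elements, and $\hat y$ is a product of two of them. But
two long root elements whose product has odd order greater than~$1$ lie in a root
subgroup $\SL_2$. So $\hat y$ centralizes a subgroup $E_7$, which is false.
\end{proof}

\begin{thm} \label{thm:gen}
 We have $\Gamma\cdot Z(\hat G)^F=\hat G^F$.
\end{thm}

\begin{proof}
Since $\hat y$ generates $G_\ad^F$ modulo $S$, it suffices to show that the image
of $\Gamma$ in $G_\ad^F$ contains $S$. Suppose not. Then its intersection with
$S$ lies in one of the subgroups of Table~\ref{tab:tori}.

\medskip\noindent{\bf Case 1.} $G=E_6$.

The involution $g_2$ lies in $A_2^\eps(q^3)$. So it has non-trivial components in
all three factors of a subgroup $A_2^3$. This is impossible for a long root
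element.

\medskip\noindent{\bf Case 2.} $G=E_7$.

An element of $N_G(E_6T_1)$ outside $E_6T_1$ interchanges two complementary
subspaces of the $56$-dimensional module. As $g_2-1$ has rank $12$ on this
module, $g_2\in E_6T_1$. Also $g_3\in E_6T_1$, so $\Gamma\le E_6T_1$. The
unipotent elements $g_1$ and $g_2$ lie in $E_6$, and hence so does $g_3$. But
$g_3$ generates a maximal torus of $G^F$, and so maps onto
$(E_6T_1/E_6)^F$, which has order $q+1$.

\medskip\noindent{\bf Case 3.} $G=F_4$.

If $q\ge4$, then $C_G(z)=L$ and $g_1$ is semisimple. If $q=2$, then $C_G(z)$ has
type $A_2+\tilde A_2$, and the unipotent part of $g_1$ lies in the factor
$\tilde A_2$ and has order at most~$2$. In both cases $g_1$ centralizes the long
root factor $A_2$ of the centralizer of its semisimple part. The eigenvalues of
$g_1$ in any representation have order dividing $q+1$.

The orders of $g_2$ and $g_3$ are prime to~$3$. So $\Gamma$ lies in a connected
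subgroup $D$ of maximal rank, of type $D_4$, $\tilde D_4$, $B_4$ or $C_4$. The
short root subgroup $\tilde D_4$ contains no long root elements. In the other
cases let $V$ be an $8$-dimensional irreducible module for $D$. All eigenvalues
of $g_3$ on $V$ have order divisible by $r$, and $r$ does not divide $q+1$.

If $D$ is $D_4$ or $B_4$, it contains all long root subgroups with respect to
any of its maximal tori. So it contains the above $A_2$, and $g_1$ has an
eigenspace of dimension at least $3$ on $V$. But $g_2-1$ has rank $2$, contrary
to Lemma~\ref{lem:eigen}.

If $D=C_4$, then $q=2$ and $g_2$ is a transvection on $V$. The element $g_1$ has
at most three eigenvalues, and Jordan blocks of size at most~$2$. So it has an
eigenspace of dimension at least $2$, again contrary to Lemma~\ref{lem:eigen}.

\medskip\noindent{\bf Case 4.} $G=E_8$.

Here $g_1$ has order $5$. The orbit $\hat\Omega$ is closed. So if $\Gamma$ lies in
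a parabolic subgroup, then it lies in a Levi factor \cite{BMR}. As $g_1$ and
$g_3$ have odd order, Lemma~\ref{lem:e8over} shows that $\Gamma$ lies in a
connected subgroup $A_1E_7$, $D_8$ or $A_8$.

Suppose that $\Gamma\le A_1E_7$, where the $r$-part of $g_3$ lies in $E_7$. Then
$g_3$ centralizes the factor $A_1$, so $g_3\in E_7$. If $g_2\in A_1$, then $g_3$
has order dividing~$5$, which is false. So $g_2\in E_7$ and $\Gamma\le E_7$. Now
Lemma~\ref{lem:e7} contradicts \eqref{eq:roots}.

Suppose that $\Gamma\le D_8$. In characteristic~$2$ the points of this group act
on the natural $16$-dimensional module, where $g_2-1$ has rank~$2$. Apply
Lemma~\ref{lem:eigen} to the five eigenspaces of $g_1$. It shows that at least
$16-5\cdot2=6$ eigenvalues of $g_3$ are fifth roots of unity. But $14$ of its
eigenvalues have order divisible by $r$.

Finally suppose that $\Gamma\le A_8$. Lift $g_1$ and $g_2$ to an element of order
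$5$ and a transvection in $\SL_9$. The resulting lift of $g_3$ has at least
$9-5=4$ eigenvalues which are fifth roots of unity. But $7$ of its eigenvalues
have order divisible by $r$.
\end{proof}

\section{Rigidity} \label{sec:rigid}

\begin{thm} \label{thm:rigid}
 Let $(h_1,h_2,h_3)$ be a generating triple of $\Gamma$ with product~$1$, such
 that each $h_i$ is conjugate to $g_i$ in $\Gamma$. Then $(h_1,h_2,h_3)$ is
 conjugate to $(g_1,g_2,g_3)$ in $\Gamma$.
\end{thm}

\begin{proof}
The triple $(a^{-1}h_1,h_2,ah_3)$ lies in $X(t)$. By Theorem~\ref{thm:gen}, the
group it generates maps onto $G_\ad^F$. So this group lies in no proper parabolic
subgroup.

It also has no coinvariants on $\Lie(G)$. For $F_4$, $E_6$ and $E_8$, all
composition factors of $\Lie(G)$ are non-trivial restricted modules. For $E_7$,
the vectors $(x_\gamma(1)-1)v$, with $\gamma$ a root and $v\in\Lie(G)$, span all
root vectors and all coroots, and these span $\Lie(G)$ as $G$ is simply
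connected.

By Proposition~\ref{prop:reduce}(b), $(h_1,h_2,h_3)\in\hat\Omega$. So the two
triples are conjugate under some $g\in\hat G$. Then $g^{-1}F(g)$ centralizes
$\Gamma$, and hence lies in $Z(\hat G)$. This group is connected, so by Lang's
theorem we may take $g\in\hat G^F=\Gamma\cdot Z(\hat G)^F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply the rigidity criterion (see \cite[Thm.~I.4.8]{MM}). The triple defines a
surjection onto $\Gamma$ from the geometric fundamental group of the projective
line with three rational points removed. The absolute Galois group of $\Qab$
fixes the conjugacy classes of the three inertia generators. By
Theorem~\ref{thm:rigid}, the arithmetic fundamental group over $\Qab$ therefore
preserves the kernel, and acts on $\Gamma$ by inner automorphisms. This gives a
regular extension of $\Qab(t)$ with group $\Gamma/Z(\Gamma)=G_\ad^F$, unramified
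outside the three points.

If $S=G_\ad^F$ we are done. Otherwise $G=E_6$ and $S$ has index $3$. The image of
$g_2$ lies in $S$. So the fixed field of $S$ is a regular cyclic cubic extension
of $\Qab(t)$ which is ramified at only two rational points. Placing these at $0$
and $\infty$, it has the form $\Qab(\sqrt[3]{ct})$ with $c\in\Qab$. This is a
rational function field, over which we have a regular extension with group $S$.
The last assertion follows because $\Qab$ is Hilbertian.
\end{proof}

\section{Remarks on the Suzuki and Ree Groups}

The Steinberg maps which define $\tw2B_2(q)$ and $\tw2F_4(q)$ interchange long
and short root elements. These groups thus contain no long root elements of the
ambient algebraic group, and our triples do not apply to them.

For the Suzuki groups there is a further obstacle. Their involutions lie in a
class of $B_2$ of dimension $6$, and all other non-trivial elements lie in
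classes of dimension $8$. Three such dimensions add up to $2\dim B_2=20$ only if
two of the classes consist of involutions, and then the triple generates a
dihedral group. So no triple satisfying the dimension condition used here
generates a Suzuki group.

\end{document}
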